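\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Marcinkiewicz inequalities for arbitrary weights]{Marcinkiewicz inequalities and projections for arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lagrange interpolation, Marcinkiewicz Zygmund inequality, exponential type, projection constant, Christoffel--Darboux kernel}

\begin{document}

\begin{abstract}
We prove two-sided Marcinkiewicz inequalities at interpolation nodes, for entire functions of exponential type and for polynomials in weighted $L^p$, with no regularity assumption on the weight. The constants are absolute apart from logarithmic factors. For every measure in the plane we also find a projection of norm at most $(C\log n)^{|1-2/p|}$ onto the polynomials of degree less than $n$. For $p=\infty$ this gives the bound $C\log n$, of optimal order, on all compact sets. For no $p\ne2$ can the logarithms be removed, however the nodes or the projection are chosen.
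\end{abstract}

\maketitle

\section{Introduction}

For a weight $w:\R\to[0,\infty)$ and $1<p<\infty$, write $L^p(w)$ for the space of functions $f$ with $fw\in L^p(\R)$, and $\mc{B}^p(\tau,w)$ for its subspace of entire functions of exponential type at most $\tau$. Theorems on mean convergence in this subspace, and in the space $\mc{P}_n$ of polynomials of degree less than $n$, usually come from one of two properties.
\begin{itemize}
\item (Marcinkiewicz--Zygmund inequalities) There are a set $\Lambda$, on which all finitely supported data can be interpolated, and numbers $\rho_\lambda>0$ such that every $F$ in the subspace satisfies
\begin{equation}\label{MZ}
A^{-1}\Big(\sum_{\lambda\in\Lambda}|\rho_\lambda F(\lambda)|^p\Big)^{1/p}\le\|Fw\|_p\le A\Big(\sum_{\lambda\in\Lambda}|\rho_\lambda F(\lambda)|^p\Big)^{1/p}.
\end{equation}
\item (Bounded projections) There is a linear projection of norm at most $A$ from $L^p(w)$ onto the subspace.
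\end{itemize}
For $p=2$ both hold with $A=1$, and no regularity of $w$ is needed. The first property is then Gauss quadrature, which underlies the theorem of Erd\H{o}s and Tur\'an \cite{ET}, or its extension by de Branges \cite[Theorems 22 and 23]{dB}. We ask what is left of this when $p\ne2$. Theorems \ref{thm1} and \ref{thm2} show that only logarithmic factors are lost. Theorems \ref{thm3} and \ref{thm4} show that some loss is unavoidable for each $p\ne2$.

The method is easiest to describe for projections onto $\mc{P}_n\subset L^p(\mu)$. We use the orthogonal projection for an auxiliary measure $d\nu=s^{p-2}d\mu$. If its kernel $K_\nu$ satisfies
\begin{equation}\label{schur}
\int|K_\nu(x,y)|\,s(y)\,d\nu(y)\le Ms(x),
\end{equation}
then its norm on $L^p(\mu)$ is at most $M^{|1-2/p|}$ by the Riesz--Thorin theorem. We prove that $|K_\nu|$ defines an operator of norm $O(\log n)$ on $L^2(\nu)$ for \emph{every} $\nu$. A fixed point argument then solves the nonlinear inequality \eqref{schur} with $M=O(\log n)$. The nodes in \eqref{MZ} are the Gauss nodes of a measure found in the same way.

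For $w=1$ the inequalities \eqref{MZ} go back to Plancherel and P\'olya, and on the circle to Marcinkiewicz and Zygmund \cite[ch.\ X]{Z}. Lyubarskii and Seip \cite{LS} described all admissible node sets in the unweighted case. For polynomials there are precise results for generalized Jacobi weights, see Nevai \cite{Nev} and V\'ertesi and Xu \cite{VX}. Mastroianni and Totik \cite{MT} treated doubling weights, using more nodes than the dimension. For other weights \eqref{MZ} is taken as a hypothesis, as in the recent paper \cite{ACK}. The Gauss nodes of the given weight do not work in general, since interpolation there may diverge for all $p>2$ \cite{NS}.

For entire functions, Grozev and Rahman \cite{GR} studied power weights. Gon\c{c}alves and Littmann \cite{GL}, whose paper is our starting point, proved \eqref{MZ} when $w$ is comparable to $|E_\tau|^{-1}$ for a Hermite--Biehler function $E_\tau$ whose phase has derivative comparable to $\tau$. For arbitrary weights we know of no earlier estimates better than a power of the dimension. For projections the general bound is $n^{|1/2-1/p|}$, due to Lewis \cite{Lew}.

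Several ideas below are borrowed. The scheme of bounding the entrywise modulus of an orthogonal projection and then reweighting was used for electrical flows on graphs by Schild, Rao and Srivastava \cite{SRS} and by Goranci et al.\ \cite{GHRSS}. Our change of density is related to those of Lewis \cite{Lew} and Weis \cite{Weis}. The lower bounds realize the uncomplemented diagonal subspace of Rosenthal \cite{Ros} by polynomials. They use a Cantor set with masses in its gaps, a configuration which also appears in Lacey, Sawyer and Uriarte-Tuero \cite{LSU}.

\subsection{Notation and Main Results}

The letter $C$ denotes absolute constants, $p'$ is the exponent conjugate to $p$, $n\ge2$, and
\[
\gamma=|1-2/p|.
\]

\begin{definition}[Proper weight]
A weight $w\in L^p_{\rm loc}(\R)$ is proper for $(p,\tau)$ if $\mc{B}^p(\tau,w)$ is an infinite-dimensional Banach space on which evaluation at each point of $\C$ is continuous.
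\end{definition}

This holds, for instance, whenever $w$ and $1/w$ grow at most polynomially.

\begin{theorem}\label{thm1}
Let $1<p<\infty$ and let $w$ be proper for $(p,\tau)$. There are an increasing real sequence $(\lambda_k)$, indexed by consecutive integers and with $\lambda_0=0$, numbers $\rho_k>0$, and functions $l_k\in\mc{B}^p(\tau,w)$ with $l_k(\lambda_j)=\delta_{jk}$, such that the following holds with $\theta_k=\big(C\log^2(2+|k|)\big)^{\gamma}$.
\begin{enumerate}
\item[(a)] For all $F\in\mc{B}^p(\tau,w)$,
\[
\sum_k|\theta_k^{-1}\rho_kF(\lambda_k)|^p\le\|Fw\|_p^p .
\]
\item[(b)] The Lagrange series $\sum c_kl_k$ converges in $\mc{B}^p(\tau,w)$ and
\[
\Big\|w\sum_kc_kl_k\Big\|_p^p\le\sum_k|\theta_k\rho_kc_k|^p
\]
whenever the right side is finite.
\item[(c)] The functions in $\mc{B}^p(\tau,w)$ that vanish at every $\lambda_k$ form a space of dimension at most one.
\end{enumerate}
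\end{theorem}

The factors $\theta_k$ depend neither on $w$ nor on $\tau$, and they equal $1$ when $p=2$. The one-dimensional exception in (c) already occurs in de Branges' theorem, and it disappears if one node is added. By (a) and (b), $1/\rho_k$ is the norm of evaluation at $\lambda_k$ up to the factor $\theta_k$.

For polynomials we allow general measures and the exponents $1$ and $\infty$.

\begin{theorem}\label{thm2}
Let $1\le p\le\infty$. Let $\mu$ be a $\sigma$-finite Borel measure and $w\ge0$ a Borel function on $\C$ such that $\|f\|=\|fw\|_{L^p(\mu)}$ is a norm on $\mc{P}_n$. Put $A=(C\log n)^\gamma$.
\begin{enumerate}
\item[(a)] If $\mu$ is carried by $\R$, there are $n$ real nodes $x_k$ and numbers $\rho_k>0$ such that
\[
A^{-1}\big\|(\rho_kP(x_k))_k\big\|_{\ell^p}\le\|P\|\le A\,\big\|(\rho_kP(x_k))_k\big\|_{\ell^p},\qquad P\in\mc{P}_n .
\]
If the support of $\mu$ is compact, the nodes lie in its convex hull.
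\item[(b)] There is a measure $\nu\ll\mu$ whose orthogonal projection $S_\nu$ onto $\mc{P}_n$ satisfies $\|S_\nu f\|\le A\|f\|$ for all $f$.
\end{enumerate}
\end{theorem}

The substitution $x=\tan(t/2)$ gives the same statements for trigonometric polynomials. For $p\in\{1,\infty\}$ the order $\log n$ in (b) is optimal, by the Kharshiladze--Lozinskii theorem on the circle \cite[ch.\ III.B]{Woj}. For $1<p<\infty$ the unweighted constants are bounded, but this does not persist for general weights.

\begin{theorem}\label{thm3}
Let $1<p<\infty$, $p\ne2$, and $n=2^m$. There is a smooth weight $v\ge0$ supported in $[-1,1]$ with the following properties.
\begin{enumerate}
\item[(a)] If $z_1,\dots,z_n\in\C$ and $\rho_k>0$ satisfy $\|Pv\|_p\le\|(\rho_kP(z_k))_k\|_{\ell^p}\le D\|Pv\|_p$ on $\mc{P}_n$, then $D\ge\frac1{10}(\log_2n)^{\gamma/4}$.
\item[(b)] Every projection from $L^p(v)$ onto $\mc{P}_n$ has norm at least $\frac1{10}(\log_2n)^{\gamma/4}$.
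\end{enumerate}
\end{theorem}

Thus in both problems the worst constant lies between two powers of $\log n$. We do not determine the exact exponent for $1<p<\infty$. It lies in $[\gamma/4,2\gamma]$ for $D$, and in $[\gamma/4,\gamma]$ for projections. In infinite dimension both properties can fail outright.

\begin{theorem}\label{thm4}
Let $\Psi:\R\to[1,\infty)$ tend to infinity as $x\to\infty$. There is a smooth weight with $1\le w\le\Psi$ such that for every $\tau>0$ and every $p\in(1,\infty)\setminus\{2\}$:
\begin{enumerate}
\item[(a)] there are no set $\Lambda\subset\C$ and numbers $\rho_\lambda>0$ for which $F\mapsto(\rho_\lambda F(\lambda))_\lambda$ is an isomorphism of $\mc{B}^p(\tau,w)$ onto $\ell^p(\Lambda)$;
\item[(b)] there is no bounded projection from $L^p(w)$ onto $\mc{B}^p(\tau,w)$.
\end{enumerate}
\end{theorem}

In particular the $\theta_k$ in Theorem \ref{thm1} cannot be replaced by a bounded sequence.

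\subsection{Compact Sets}

On a general compact set $X\subset\C$, the Kadec--Snobar theorem \cite{Woj} gives a projection of $C(X)$ onto $\mc{P}_n$ of norm at most $\sqrt n$. For continua, K\"ovari and Pommerenke \cite{KP} bounded the Faber partial sums by $O(n^\alpha)$ with some $\alpha<1/2$. Theorem \ref{thm2} shows that no set is worse than the circle, up to an absolute factor.

\begin{corollary}\label{cor}
Every compact set $X\subset\C$ with at least $n$ points carries a measure $\nu$ whose least squares approximations from $\mc{P}_n$ satisfy
\[
\max_X|f-S_\nu f|\le C\log n\,\min_{P\in\mc{P}_n}\max_X|f-P|,\qquad f\in C(X).
\]
\end{corollary}

\section{Background}

\subsection{Reproducing Kernels}

Let $\nu$ be a measure on $\C$ for which the $L^2(\nu)$-norm is finite and nondegenerate on $\mc{P}_n$. We write $K_\nu(x,y)$ for the kernel of $S_\nu$, so that $\iint|K_\nu|^2d\nu\,d\nu=n$. For $a\in\C$ and $r>0$ consider the unit vector
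\[
\xi(z)=(\xi_1(z),\xi_2(z))=\frac{(r,\,z-a)}{\sqrt{r^2+|z-a|^2}}\in\C^2
\]
and the chordal distance
\[
\chi_{a,r}(x,y)=|\xi_1(x)\xi_2(y)-\xi_2(x)\xi_1(y)|=\frac{r|x-y|}{\sqrt{r^2+|x-a|^2}\sqrt{r^2+|y-a|^2}} .
\]
Note that $\chi_{a,r}^2=1-|\langle\xi(x),\xi(y)\rangle|^2$.

\begin{definition}[Localized kernel]
The kernel $k(x,y)$ of a contraction from $L^2(\nu')$ to $L^2(\nu)$ is localized if
\begin{equation}\label{loc}
\iint|k(x,y)|^2\chi_{a,r}(x,y)^2\,d\nu(x)\,d\nu'(y)\le1\quad\text{for all }a\in\C,\ r>0 .
\end{equation}
\end{definition}

The next lemma is a trace estimate in the spirit of Berger and Shaw \cite{BS}.

\begin{lemma}\label{K-loc}
The kernel $K_\nu$ is localized, with $\nu'=\nu$.
\end{lemma}

\begin{proof}
The operator $\xi_1S_\nu\bar\xi_1+\xi_2S_\nu\bar\xi_2$ is positive and has kernel $K_\nu(x,y)\langle\xi(x),\xi(y)\rangle$, so its trace is $n$. Its range lies in $(r^2+|z-a|^2)^{-1/2}\mc{P}_{n+1}$, so it has at most $n+1$ nonzero eigenvalues. The sum of their squares is therefore at least $n^2/(n+1)>n-1$. This sum equals $\iint|K_\nu|^2(1-\chi_{a,r}^2)=n-\iint|K_\nu|^2\chi_{a,r}^2$.
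\end{proof}

\subsection{Connection with Gauss Quadrature}\label{gauss}

Now let $\nu$ be carried by $\R$. Its moments of order at most $2n-2$ are finite. Prescribe any real value for the moment of order $2n-1$. These moments define the Hermitian form $\int xP\overline Q\,d\nu$ on $\mc{P}_n$, and hence a self-adjoint operator on $\mc{P}_n$ which acts on $\mc{P}_{n-1}$ as multiplication by $x$. An eigenvector $e_k$ with eigenvalue $x_k$ is orthogonal to $(x-x_k)\mc{P}_{n-1}$, and so
\begin{equation}\label{eval}
\langle P,e_k\rangle=P(x_k)\langle1,e_k\rangle,\qquad P\in\mc{P}_n .
\end{equation}
It follows that the eigenvalues $x_1>\dots>x_n$ are simple. We normalize by $\|e_k\|_{L^2(\nu)}=1$ and $\langle1,e_k\rangle>0$, and call $(e_k)$ a \emph{Gauss basis}. It is orthonormal, it depends continuously on the moments, and $e_k(x_j)=0$ for $j\ne k$.

If $\mc{P}_{n+1}\subset L^2(\nu)$ and the true moment is used, the $x_k$ are the usual Gauss nodes. They then lie in the convex hull of the support, and \eqref{eval} holds on $\mc{P}_{n+1}$.

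\begin{lemma}\label{e-loc}
Let $\nu'$ be counting measure on any set of the nodes $x_j$. Then $k(x,x_j)=e_j(x)$ is localized.
\end{lemma}

\begin{proof}
The kernel defines an isometry $V$. By the Cauchy--Schwarz inequality in $\C^2$, the operator $c\mapsto\xi_1V(\xi_2c)-\xi_2V(\xi_1c)$ is a contraction. Its kernel has modulus $|k|\chi_{a,r}$. Its rank is at most one, because each $(x-x_j)e_j(x)$ is a multiple of $\prod_i(x-x_i)$. Hence its Hilbert--Schmidt norm is at most $1$.
\end{proof}

\subsection{Finite Sections}

The following lemma lets us pass from polynomials to entire functions. The auxiliary function in its proof is the one used in de Branges' ordering theorem \cite{dB}.

\begin{lemma}\label{sections}
Let $1<p<\infty$ and let $w$ be proper for $(p,\tau)$. There is $G\in\mc{B}^p(\tau,w)$ with infinitely many zeros, none of them real, such that the increasing spaces
\[
\mc{X}_n=(G/Q_n)\,\mc{P}_n
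\]
have dense union in $\mc{B}^p(\tau,w)$. Here $Q_n$ is the monic polynomial formed from the first $n-1$ zeros of $G$, counted with multiplicity.
\end{lemma}

\begin{proof}
The space has no common zeros, since zeros can be divided out. Let $(F_j)_{j\ge1}$ be dense in its unit sphere. Put $G=\sum2^{-j}t_jF_j$, where the $t_j$ are independent and uniform in the unit disk.

Almost surely $G$ has no real zero. Indeed, each of the countably many zeros of $F_1$ is a zero of $G$ with probability $0$. Given $t_2,t_3,\dots$, any other real zero forces $t_1$ into the image of $\R$ under a meromorphic function, which has area $0$.

Next, $\E|F_j(z)/G(z)|\le2^{j+1}$ for each $z$. By Fatou's lemma, almost surely
\begin{equation}\label{ratio}
\liminf_{R\to\infty}R^{-2}\int_{|z|<R}|F_j/G|\,dA<\infty\quad\text{for all }j,
\end{equation}
where $dA$ is area measure. Fix a $G$ with both properties.

Let $\phi(F)=\int Fwg\,dx$, with $g\in L^{p'}(\R)$, annihilate $G/Q$ for every polynomial $Q$ dividing $G$, including $Q=1$. It suffices to show that $\phi(F)=0$ for $F=F_j$; the number of zeros is then infinite because the dimension is. Put $\mc{C}_F(z)=\int Fwg\,(x-z)^{-1}dx$. The function $t\mapsto\int_{|z|<1}|(t-z)^{-1}+z^{-1}|\,dA$ is bounded and tends to $0$ as $t\to0$. Scaling and dominated convergence give
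\begin{equation}\label{cauchy}
\int_{|z|<R}\Big|\mc{C}_F(z)+\frac{\phi(F)}z\Big|\,dA=o(R),\qquad\int_{|z|<R}|\mc{C}_G|\,dA=o(R).
\end{equation}
Consider
\[
H(z)=\frac1{G(z)}\int_\R\frac{F(x)G(z)-G(x)F(z)}{x-z}\,w(x)g(x)\,dx .
\]
The integral is entire, and $H=\mc{C}_F-(F/G)\mc{C}_G$ off the real line. By the choice of $\phi$, the function $\mc{C}_G$ vanishes at the zeros of $G$ to at least the same order. So $H$ is entire.

By \eqref{ratio}, \eqref{cauchy} and the Cauchy--Schwarz inequality, along some sequence $R\to\infty$,
\[
\int_{|z|<R}\Big|H(z)+\frac{\phi(F)}z\Big|^{1/2}dA=o(R^{3/2}).
\]
In particular the means of the subharmonic function $|H|^{1/2}$ over these disks tend to $0$, so $H=0$. The same estimate now gives $\phi(F)=0$.
\end{proof}

\section{Marcinkiewicz Inequalities}

The logarithm enters through the following estimate.

\begin{lemma}\label{modulus}
If $k$ is localized and $\iint|k|^2d\nu\,d\nu'\le N$, where $N\ge2$, then the operator with kernel $|k|$ has norm at most $C\log N$.
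\end{lemma}

\begin{proof}
The part of $|k|$ on the diagonal $x=y$ acts as a diagonal matrix on the common atoms of $\nu$ and $\nu'$. Its entries are moduli of entries of a contraction, so its norm is at most $1$. For the remaining part we may, by monotone convergence, restrict $x$ and $y$ to a bounded set $S_0$. Since \eqref{loc} is invariant under translation and dilation, we may assume $S_0\subset[0.7,0.9]^2$.

Take the grid of half-open dyadic squares of side at most $1$, and its translates by $(1+i)/3$ and $2(1+i)/3$. In each of these three grids, $S_0$ lies in one unit square. Call $(x,y)$ \emph{good} for a grid if $x$ and $y$ lie in a common square of side at most $6|x-y|$.

Every pair of distinct points of $S_0$ is good for some grid. To see this, choose a dyadic $\ell\le1$ with $3|x-y|<\ell\le6|x-y|$. At scale $\ell$, parallel lines of different grids are at least $\ell/3$ apart. So at most one grid separates the real parts of $x$ and $y$, and at most one separates the imaginary parts.

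It is thus enough to treat the kernel $k_0$ which equals $|k|$ on the good pairs of one grid and $0$ elsewhere. For a Borel set $S\subset S_0$ let $\mc{N}(S)$ be the norm of the operator with kernel $k_01_{S\times S}$, and put $e(S)=\iint_{S\times S}k_0^2$. Then $\mc{N}(S)^2\le e(S)$, and $e$ is superadditive.

Suppose $e(S)>1$. The squares $Q$ with $e(S\cap Q)>e(S)/2$ form a nonempty chain. The chain is finite because $k_0$ vanishes on the diagonal. Let $Q$ be its smallest member, with center $a$ and side $r$. The four children of $Q$ and the complement of $Q$ divide $S$ into sets $S_1,\dots,S_5$ with $e(S_i)\le e(S)/2$.

Let $(x,y)$ be a good pair with points in different sets $S_i$. One of the points, say $x$, lies in $Q$, and every square containing both contains $Q$. Hence $r\le6|x-y|$, $|x-a|\le r$ and $|y-a|\le7|x-y|$. This gives $\chi_{a,r}(x,y)^2\ge1/170$. By \eqref{loc}, these pairs contribute an operator of Hilbert--Schmidt norm less than $14$. The rest is block diagonal, and so
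\[
\mc{N}(S)\le14+\max_i\mc{N}(S_i).
\]
After $\lceil\log_2N\rceil$ steps all sets have $e\le1$. Therefore $\mc{N}(S_0)\le14\lceil\log_2N\rceil+1$.
\end{proof}

\subsection{Upper Bounds}\label{upper}

Let $1\le p<\infty$, and suppose the $L^p(\mu)$-norm is finite and nondegenerate on $\mc{P}_n$. Let $h$ be the positive multiple of $(1+|z|)^{n-1}$ with $\|h\|_{L^p(\mu)}=1$. We work in the Banach space of continuous real functions $g$ on $\C$ with finite norm $\sup|g|/h$, and put $\mc{L}(g)=\int gh^{p-1}d\mu$.

The set $\{|P|:P\in\mc{P}_n,\ \mc{L}(|P|)=1\}$ is compact, and so is its closed convex hull $\mc{K}$. Every $s$ in $\mc{S}=h+\mc{K}$ is comparable to $h$, uniformly in $s$. We put
\[
d\nu_s=s^{p-2}d\mu,\qquad s\in\mc{S}.
\]
The inner product of $L^2(\nu_s)$ on $\mc{P}_n$ is nondegenerate and depends continuously on $s$.

We use two families of kernels. The first is $A_s=|K_{\nu_s}|$. The second is
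\begin{equation}\label{second}
A_s(x,y)=\sum_kd_k^{-2}|e_k(x)|\,|e_k(y)|,
\end{equation}
where the $d_k>0$ are fixed and $(e_k)$ is an orthonormal basis of $\mc{P}_n\subset L^2(\nu_s)$ that depends continuously on $s$.

\begin{lemma}\label{fixed}
In either case, suppose $A_s$ has norm at most $M$ on $L^2(\nu_s)$ for all $s\in\mc{S}$. Then some $s\in\mc{S}$ satisfies
\[
\int A_s(x,y)s(y)\,d\nu_s(y)\le2Ms(x),\qquad x\in\C .
\]
\end{lemma}

\begin{proof}
Denote the left side by $Ts(x)$. This is a nonzero positive superposition of moduli of elements of $\mc{P}_n$, so $Ts/\mc{L}(Ts)\in\mc{K}$. The map $T$ is continuous, because $A_s(x,y)/(h(x)h(y))$ depends continuously on $s$ in the uniform norm. By Schauder's theorem, $s\mapsto h+Ts/\mc{L}(Ts)$ has a fixed point in $\mc{S}$. Thus $Ts=c(s-h)\le cs$ with $c>0$.

It remains to bound $c$. With norms in $L^p(\mu)$, H\"older's inequality gives $\|s\|_p\ge\mc{L}(s)=2$, and so $\int hs^{p-1}d\mu\le\|s\|_p^{p-1}\le\frac12\|s\|_p^p$. Hence
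\[
\frac c2\|s\|_p^p\le c\int(s-h)s^{p-1}d\mu=\int(Ts)\,s\,d\nu_s\le M\int s^2d\nu_s=M\|s\|_p^p .\qedhere
\]
\end{proof}

\begin{proposition}\label{basis}
Let $d_k$ and $e_k$ be as in \eqref{second}, and suppose that
\begin{equation}\label{hyp}
\int\Big|\sum_kc_kd_k^{-1}|e_k|\Big|^2d\nu_s\le\frac12\sum_k|c_k|^2
\end{equation}
for all $s\in\mc{S}$ and all scalars $c_k$. Then for some $s\in\mc{S}$ and some $\rho_k>0$,
\[
\sum_k\big|d_k^{-\gamma}\rho_k\langle P,e_k\rangle\big|^p\le\int|P|^pd\mu\le\sum_k\big|d_k^{\gamma}\rho_k\langle P,e_k\rangle\big|^p,\qquad P\in\mc{P}_n,
\]
with inner products taken in $L^2(\nu_s)$.
\end{proposition}

\begin{proof}
By \eqref{hyp}, Lemma \ref{fixed} applies to \eqref{second} with $M=1/2$. For the resulting $s$ define $r_k>0$ by the first relation below. The lemma gives the second:
\begin{equation}\label{two}
\int d_k^{-1}|e_k|s\,d\nu_s=r_k,\qquad\sum_kd_k^{-1}r_k|e_k|\le s .
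\end{equation}
Let $\ell^q(r^2)$ be the sequence space in which the index $k$ has mass $r_k^2$, and define
\[
V:\ell^q(r^2)\to L^q(s^p\mu),\qquad Vc=\frac1s\sum_kc_kr_ke_k .
\]
For $q=2$ this is an isometry, so $V^*V=I$. Let $d$ denote multiplication by $(d_k)$. By \eqref{two}, $Vd^{-1}$ is a contraction for $q=1$ and for $q=\infty$.

Stein's interpolation theorem, applied to $Vd^{-\zeta}$ on the strip $0\le\Re\zeta\le1$, shows that $Vd^{-\gamma}$ is a contraction for $q=p$ and for $q=p'$. By duality $d^{-\gamma}V^*$ is a contraction for $q=p$. Hence
\[
\|d^{-\gamma}c\|_{\ell^p(r^2)}\le\|Vc\|_{L^p(s^p\mu)}\le\|d^\gamma c\|_{\ell^p(r^2)} .
\]
Take $c_k=\langle P,e_k\rangle/r_k$, so that $Vc=P/s$, and put $\rho_k=r_k^{2/p-1}$.
\end{proof}

\subsection{Lower Bounds}

Fix $m\ge1$ and $p\in(1,\infty)\setminus\{2\}$. We first study a model. Let $\E$ be the mean over $\eta\in\{-1,1\}^m$. A \emph{vertex} of level $k$, where $0\le k<m$, is a subset $I$ of this cube obtained by fixing $\eta_1,\dots,\eta_k$. Its measure is $|I|=2^{-k}$, so $\sum_I|I|=m$. For a function $u$ on the cube put
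\[
h_I=\eta_{k+1}1_I,\qquad\E_Iu=|I|^{-1}\E(u1_I),\qquad a_I(u)=|I|^{-1}\E(uh_I).
\]
Both $|\E_Iu|$ and $|a_I(u)|$ are at most $|I|^{-1/p}\|u\|_p$. Set
\[
W=m^{(1-2/p)/4},\qquad\Gamma=m^{\gamma/4}=\max(W,W^{-1}),
\]
so that $m^{1/2-1/p}=W^2$. Let $Z$ be the space of pairs $(u,b)$, with $b=(b_I)_I$, normed by
\[
\|(u,b)\|^p=\|u\|_p^p+W^p\sum_I|I|\,|b_I|^p .
\]
Let $Y\subset Z$ be the graph $\{(u,a(u))\}$. We identify its elements with the functions $u$.

\begin{lemma}\label{model}
Every projection of $Z$ onto $Y$ has norm at least $\Gamma/2$. Moreover, let $\Phi=(\phi_j)$ be a finite family of functionals of the form $\phi_j=\alpha_j\E_{I_j}+\beta_ja_{I_j}$, and suppose that
\begin{enumerate}
\item[(i)] $\|\Phi u\|_{\ell^p}\le D\|u\|_Y$ for all $u$;
\item[(ii)] $\|\Phi u\|_{\ell^p}\ge\|u\|_Y$ whenever $\E u=0$;
\item[(iii)] $\|\sum c_j\phi_j\|_{Y^*}\ge\|c\|_{\ell^{p'}}$ for all $c$.
\end{enumerate}
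Then $D\ge\Gamma/8$.
\end{lemma}

\begin{proof}
Let $\sigma=(\sigma_I)$ be independent random signs, with expectation $\E_\sigma$. Put $R=\sum\sigma_Ih_I$, so that $\|R\|_2=\sqrt m$.

Write a projection as $Q(u,b)=Q_1u+Q_2b$, and let $\delta_I$ be the unit vectors in the variable $b$. From $Q_1h_I+Q_2\delta_I=h_I$ we get $m=T_1+T_2$, where
\begin{align*}
T_1&=\sum_I|I|\,a_I(Q_1h_I)=\E_\sigma\sum_I|I|\,\sigma_Ia_I(Q_1R),\\
T_2&=\sum_I|I|\,a_I(Q_2\delta_I)=\E_\sigma\E(R\,Q_2\sigma).
\end{align*}
If $p>2$, then $|a_I(Q_1h_I)|\le\|Q\|/W$, and $|T_2|\le\sqrt m\,\|Q\|Wm^{1/p}=m\|Q\|/W$. If $p<2$, then $|a_I(Q_2\delta_I)|\le W\|Q\|$, and $|T_1|\le m^{1/p'}W^{-1}\|Q\|\sqrt m=mW\|Q\|$. In both cases $m\le2m\|Q\|/\Gamma$.

For the second claim suppose $D<\Gamma/8$. Taking $u=1$ in (i) gives $\|\alpha\|_{\ell^p}\le D$.

Let $p<2$. By (iii), $|I_j|^{1/p}\le|\alpha_j|+|\beta_j|$. We have $\beta_j=\E_\sigma(\sigma_{I_j}\phi_j(R))$ and $\|R\|_Y\le2Wm^{1/p}$, so (i) gives $\|\beta\|_{\ell^p}\le2DWm^{1/p}$. Since $Wm^{1/p}\ge1$, it follows that
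\[
\sum_j|I_j|\le(3DW)^pm\le m/2 .
\]
Let $R'$ be the part of the sum $R$ over the vertices that are not among the $I_j$. Then $\|R'\|_Y\ge W(m/2)^{1/p}$. Also $\phi_j(R')=\alpha_j\E_{I_j}R'$ and $\E_\sigma|\E_{I_j}R'|^2\le m$. Averaging the $p$th power of (ii) gives $W(m/2)^{1/p}\le D\sqrt m$. Hence $D\ge\Gamma/2$, a contradiction.

Let $p>2$. Let $\mc{G}$ be the set of vertices $I$ with $\sum_{I_j\subsetneq I}|\alpha_j|^p\le\frac12W^p|I|$. On each level the other vertices have total measure at most $2(D/W)^p\le1/2$, so $\sum_{\mc{G}}|I|\ge m/2$. We have
\[
\|\Phi h_I\|_{\ell^p}^p=\sum_{I_j=I}|\beta_j|^p+\sum_{I_j\subsetneq I}|\alpha_j|^p,\qquad\|h_I\|_Y^p=(1+W^p)|I| .
\]
The first sum has at most two terms, since the $\phi_j$ are linearly independent by (iii). By (i) and (ii), each $I\in\mc{G}$ therefore has an index $j=j(I)$ with $I_j=I$ and
\[
\tfrac12W|I|^{1/p}\le|\beta_j|\le2DW|I|^{1/p}.
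\]
For these indices put $c_j=\sigma_I|I|/\beta_j$ and $q_I=\alpha_j/\beta_j$, and put $c_j=0$ otherwise. Then $\|c\|_{\ell^{p'}}\ge m^{1/p'}/(4DW)$ and $\sum_{\mc{G}}|I||q_I|^p\le(2D/W)^p\le1$.

The functional $\sum c_j\phi_j$ is $u\mapsto\E(ug)$ with $g=\sum_{\mc{G}}\sigma_I(h_I+q_I1_I)$, and its norm is at most $\|g\|_2$. Since $|q_I|^2\le1+|q_I|^p$,
\[
\E_\sigma\|g\|_2^2=\sum_{\mc{G}}|I|(1+|q_I|^2)\le2m+1\le4m .
\]
Now (iii) gives $m^{1/p'}/(4DW)\le2\sqrt m$, that is, $D\ge\Gamma/8$. This is again a contradiction.
\end{proof}

We now realize the model by polynomials. Let $n=2^m$ and $0<\eps<1/4$. For a point $\eta$ of the cube, and a vertex $I$ determined by $\eta_1,\dots,\eta_k$, put
\[
t_\eta=\sum_{i=1}^m\eta_i\eps^i,\qquad y_I=\sum_{i=1}^k\eta_i\eps^i .
\]
These points are distinct. With $\omega(z)=\prod_\eta(z-t_\eta)$ define
\[
P_u(z)=\omega(z)\,\E\frac{u(\eta)}{z-t_\eta}.
\]
The map $u\mapsto P_u$ is a bijection onto $\mc{P}_n$, and $P_u\in\mc{P}_{n-1}$ exactly when $\E u=0$. Fix a nonzero smooth $\psi\ge0$ supported in $[-1,1]$, and let
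\[
v_{m,\eps}(x)=\sum_\eta\frac n{|\omega'(t_\eta)|}\,\psi\Big(\frac{x-t_\eta}{\ell/n}\Big)+\sum_I\frac{m^{1/4}\eps^{k+1}}{|I|\,|\omega(y_I)|}\,\psi\Big(\frac{x-y_I}{\ell|I|m^{-1/2}}\Big),
\]
where $k$ is the level of $I$. We choose $\ell=\ell(m,\eps)$ so small that the bumps are disjoint and lie in $[-1,1]$, and that $|P_u(x)-P_u(c)|v_{m,\eps}(x)\le\eps\max|u|$ on the bump with center $c$. The weight does not depend on $p$.

\begin{proposition}\label{realize}
For all sufficiently small $\eps$, depending on $m$ and $p$, the weight $v=v_{m,\eps}$ has the following properties. Every projection of $L^p(v)$ onto $\mc{P}_n$ has norm at least $\Gamma/10$. If a finite family of functionals $P\mapsto\rho_jP(z_j)$, with $z_j\in\C$, satisfies {\rm(i)} and {\rm(iii)} on $\mc{P}_n\subset L^p(v)$ and the inequality in {\rm(ii)} on $\mc{P}_{n-1}$, then $D\ge\Gamma/10$.
\end{proposition}

\begin{proof}
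Divide the norm of $L^p(v)$ by $\ell^{1/p}\|\psi\|_p$; this does not affect the claims. Let $\iota(u,b)$ be the function equal to $\omega'(t_\eta)u(\eta)/n$ on the bump at $t_\eta$, and to $-\eps^{-k-1}|I|\omega(y_I)b_I$ on the bump at $y_I$. Then $\iota:Z\to L^p(v)$ is an isometry.

We have $y_I-t_\eta=-\eta_{k+1}\eps^{k+1}(1+O(\eps))$ for $\eta\in I$, and $|y_I-t_\eta|\ge\eps^k$ for $\eta\notin I$. Hence, as $\eps\to0$,
\[
P_u(t_\eta)=\frac{\omega'(t_\eta)u(\eta)}n,\qquad P_u(y_I)=-\eps^{-k-1}|I|\,\omega(y_I)\big(a_I(u)+o(1)\|u\|_Y\big).
\]
It follows that $\|P_u-\iota(u,a(u))\|=o(1)\|u\|_Y$.

Suppose there are projections $S$ of norm less than $\Gamma/10$ along a sequence $\eps\to0$. Define $Q:Z\to Y$ by $P_{Q(u,b)}=S\iota(u,b)$. A subsequence of these maps converges to a projection of norm at most $\Gamma/10$, contrary to Lemma \ref{model}.

Suppose next that there are families with $D<\Gamma/10$ along a sequence $\eps\to0$. By (iii) they have at most $n$ members, and by (i) the members are bounded. A subsequence converges to a family on $Y$ satisfying (i)--(iii) with $D=\Gamma/10$. This contradicts Lemma \ref{model}, once we show that every limit of weighted evaluations has the form $\alpha\E_I+\beta a_I$.

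Let $z=z(\eps)$ be the evaluation point. Along a subsequence, the point $t_\eta$ nearest to $z$ has a fixed index $\eta^0$. Then $P_u(z)$ is a multiple of $\E(ug)$, where
\[
g(\eta^0)=1,\qquad g(\eta)=\frac{z-t_{\eta^0}}{z-t_\eta}\quad(\eta\ne\eta^0),\qquad|g|\le1 .
\]
If $z=t_{\eta^0}$, this functional has the required form. Otherwise put $q_i=2\eta^0_i\eps^i/(z-t_{\eta^0})$. If $\eta$ first differs from $\eta^0$ in place $i$, then $1/g(\eta)=1+q_i(1+O(\eps))$.

We may assume that each $q_i$ converges in $\C\cup\{\infty\}$. Since $|q_{i+1}|=\eps|q_i|$, there is $i_0\in\{1,\dots,m\}$ with $q_i\to\infty$ for $i<i_0$ and $q_i\to0$ for $i>i_0$. So the limit of $g$ vanishes outside the vertex $I\ni\eta^0$ of level $i_0-1$, and it is constant on each half of $I$. It is therefore a combination of $1_I$ and $h_I$.
\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
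Write $\|F\|=\|Fw\|_p$, and take $G$ and $\mc{X}_n$, $n\ge3$, from Lemma \ref{sections}. To $F=GP/Q_n\in\mc{X}_n$ associate $\check P(y)=y^{n-1}P(1/y)$. Then $\|F\|=\|\check P\|_{L^p(\mu)}$, where $\mu$ is the image of $|x^{n-1}Gw/Q_n|^pdx$ under $y=1/x$. We apply Section \ref{upper} to this measure.

For $s\in\mc{S}$ let $e_1,\dots,e_{n-1}$ be the Gauss basis of $\mc{P}_{n-1}\subset L^2(\nu_s)$ formed with the true moments, with nodes $y_1>\dots>y_{n-1}$. Let $e_0$ be the orthonormal polynomial of degree $n-1$. Then $\langle\check P,e_0\rangle$ is a multiple of $P(0)$, and $\langle\check P,e_k\rangle$ is a multiple of $\check P(y_k)$ by \eqref{eval}. The points $\lambda_0^n=0$ and $\lambda_k^n=1/y_k$ lie in cyclic order on $\R\cup\{\infty\}$. We read $k$ modulo $n$ and choose $-n/2<k\le n/2$.

For $j\ge0$ consider the indices $k\ne0$ with $2^j\le\log_2(2+|k|)<2^{j+1}$. By Lemmas \ref{e-loc} and \ref{modulus}, the map $c\mapsto\sum c_k|e_k|$ over these indices has norm at most $C2^j$ from $\ell^2$ to $L^2(\nu_s)$. Since $\sum2^j4^{-j}<\infty$, \eqref{hyp} holds with $d_k=C\log^2(2+|k|)$ and $C$ large enough. Put $\theta_k=d_k^\gamma$. Proposition \ref{basis} gives a basis $(\phi_k^n)$ of $\mc{X}_n^*$ with
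\begin{equation}\label{finite}
\sum_k|\theta_k^{-1}\phi_k^n(F)|^p\le\|F\|^p\le\sum_k|\theta_k\phi_k^n(F)|^p,\qquad F\in\mc{X}_n .
\end{equation}
After multiplication by unimodular constants, $\phi_k^n(F)=\rho_k^nF(\lambda_k^n)$ with $\rho_k^n>0$ if $\lambda_k^n$ is finite. If $\lambda_k^n=\infty$, then $\phi_k^n(F)$ is a multiple of the coefficient of $x^{n-1}$ in $P$. Let $L_k^n\in\mc{X}_n$ be the dual basis. By \eqref{finite},
\begin{equation}\label{bounds}
\Big\|\sum_kc_kL_k^n\Big\|^p\le\sum_k|\theta_kc_k|^p,\qquad\rho_k^n\le\frac{\theta_k\|G\|}{|G(\lambda_k^n)|}.
\end{equation}

We now let $n\to\infty$. The uniform boundedness principle gives $|F(z)|\le C_we^{(\tau+1)|z|}\|F\|$ on $\mc{B}^p(\tau,w)$, where $C_w$ denotes constants that do not depend on $n$, $z$ or $F$. By \eqref{bounds}, the functions $L_0^n$ are bounded in norm, and $L_0^n(0)=1/\rho_0^n$ is bounded below. They vanish at all other finite nodes. Jensen's formula shows that $[-r,r]$ contains at most $C_w(1+r)$ nodes. Hence
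\begin{equation}\label{count}
|k|\le C_w(1+|\lambda_k^n|).
\end{equation}

Pass to a subsequence along which each $\lambda_k^n$ converges to some $\lambda_k\in\R\cup\{\infty\}$, and let $\mc{I}=\{k:\lambda_k\ne\infty\}$. By \eqref{bounds} we may also assume that for $k\in\mc{I}$ we have $\rho_k^n\to\rho_k$ and $L_k^n\to L_k$ weakly in $\mc{B}^p(\tau,w)$, hence locally uniformly. Then $\rho_jL_k(\lambda_j)=\delta_{jk}$ on $\mc{I}$. So the $\rho_k$ are positive and the $\lambda_k$ are distinct. The cyclic order and the bound on the number of nodes show that $\mc{I}$ consists of consecutive integers and that $\lambda_k$ increases.

Put $l_k=\rho_kL_k$. Part (a) follows from \eqref{finite} and Fatou's lemma, first on $\bigcup\mc{X}_n$ and then by density. Part (b) for finite sums follows from \eqref{bounds} and weak lower semicontinuity of the norm. The general case follows by completeness.

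For (c), let $F$ vanish at every $\lambda_k$, $k\in\mc{I}$, and at $i$. It suffices to show that $F=0$. Choose $F_n\in\mc{X}_n$ with $F_n\to F$ and $F_n(i)=0$. For large $n$ the function $G/Q_n$ does not vanish at $i$, so $F_n/(z-i)\in\mc{X}_n$. By \eqref{finite},
\[
\Big\|\frac{F_n}{z-i}\Big\|^p\le\sum_k\Big|\frac{\theta_k^2}{\lambda_k^n-i}\Big|^p\,\big|\theta_k^{-1}\phi_k^n(F_n)\big|^p,
\]
where a term with $\lambda_k^n=\infty$ is zero. By \eqref{count} and \eqref{finite}, the terms with large $|k|$ have a small sum, uniformly in $n$. Each fixed term tends to $0$, because either $\lambda_k^n\to\infty$ or $\phi_k^n(F_n)\to\rho_kF(\lambda_k)=0$. Thus $F=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Let $p<\infty$, and absorb $w^p$ into $\mu$.

For (a), use the Gauss basis of $\mc{P}_n\subset L^2(\nu_s)$ from Section \ref{gauss}. Take the true moment of order $2n-1$ if the support is compact, and the value $0$ otherwise. By Lemmas \ref{e-loc} and \ref{modulus}, \eqref{hyp} holds with all $d_k=C\log n$. Now apply Proposition \ref{basis} and \eqref{eval}.

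For (b), Lemmas \ref{K-loc}, \ref{modulus} and \ref{fixed} give $s$ and $\nu=\nu_s$ satisfying \eqref{schur} with $M=C\log n$. The operator $f\mapsto s^{-1}S_\nu(sf)$ has the Hermitian kernel $K_\nu(x,y)/(s(x)s(y))$ with respect to $s^p\mu$. Its norm is $1$ on $L^2(s^p\mu)$. By \eqref{schur} it is at most $M$ on $L^1(s^p\mu)$ and $L^\infty(s^p\mu)$. So it is at most $M^\gamma$ on $L^p(s^p\mu)$, and this is the norm of $S_\nu$ on $L^p(\mu)$.

Let $p=\infty$. We may replace $\mu$ by an equivalent probability measure. Since $\mc{P}_n$ has finite dimension, there is $2<q<\infty$ with $n^{1/q}\le2$ and $\|Pw\|_\infty\le2\|Pw\|_q$ on $\mc{P}_n$. Also $\|fw\|_q\le\|fw\|_\infty$ for all $f$. So the nodes and the measure obtained for $q$ work for $p=\infty$, with constants larger by a factor of at most $4$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Take $v$ from Proposition \ref{realize}, which gives (b). In (a), the map $P\mapsto(\rho_kP(z_k))_k$ is a bijection whose inverse is a contraction. So (i)--(iii) hold, and the proposition applies again.
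\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm4}]
Let $(v_j,n_j)_{j\ge1}$ be a sequence in which each pair $(v_{m,\eps},2^m)$ with rational $\eps$ occurs infinitely often. Put $\delta_j=2^{-j}$ and
\[
w_j(x)=\delta_j^{-n_j}v_j\Big(\frac{x-b_j}{\delta_j}\Big),\qquad w=1+\sum_jw_j .
\]
Here, with $H_j=\max w_j$ and $b_0=0$, we choose $b_j$ so that $b_j-b_{j-1}\ge2+H_1+\dots+H_j$ and $\Psi\ge1+H_j$ on $[b_j-1,\infty)$. Then $w$ is smooth, $1\le w\le\Psi$, and
\begin{equation}\label{away}
w(x)-w_j(x)\le1+|x-b_j| .
\end{equation}

Fix $p$, $\tau$ and $m$. Fix $v=v_{m,\eps}$ as in Proposition \ref{realize}, with $\eps$ rational, and let $n=2^m$. Below, $j\to\infty$ through the indices with $(v_j,n_j)=(v,n)$. Write $\delta=\delta_j$, $\kappa=\delta^{n-1/p}$ and $\zeta=(z-b_j)/\delta$.

For $F\in\mc{B}^p(\tau,w)$ let $UF(\zeta)=F(z)/\kappa$, so that $\|(UF)v\|_p=\|Fw_j\|_p$. Let $TF\in\mc{P}_n$ be the Taylor polynomial of $UF$ at $0$. Since $w\ge1$, we have $|F(z)|\le C_{p,\tau}\|Fw\|_p$ for $|\Im z|\le1$. Hence, uniformly for bounded $\zeta$,
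\begin{equation}\label{taylor}
|UF-TF|=O(\delta^{1/p})\|Fw\|_p,\qquad\|(TF)v\|_p\le(1+o(1))\|Fw\|_p .
\end{equation}

In the other direction, fix an entire function $g$ of exponential type $\tau$ that decreases rapidly on $\R$ and has $g(0)=1$. For $P\in\mc{P}_n$ put $EP(z)=\kappa P(\zeta)g(z-b_j)$. By \eqref{away},
\[
\|(w-w_j)EP\|_p=O(\kappa\delta^{1-n})=O(\delta^{1-1/p}).
\]
Also $UEP\to P$ locally uniformly. Thus $EP\in\mc{B}^p(\tau,w)$, $\|(EP)w\|_p\to\|Pv\|_p$, and $TEP\to P$.

Suppose $S$ is a bounded projection onto $\mc{B}^p(\tau,w)$. The map $Jf=\kappa f(\zeta)w_j/w$ is an isometry from $L^p(v)$ into $L^p(w)$, and $JP-EP\to0$ in $L^p(w)$. So the maps $TSJ:L^p(v)\to\mc{P}_n$ have norm at most $(1+o(1))\|S\|$, and their restrictions to $\mc{P}_n$ tend to the identity. Composing with the inverses of these restrictions gives projections, and Proposition \ref{realize} yields $\|S\|\ge\Gamma/10$. Since $m$ is arbitrary, (b) follows.

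Suppose $\Phi F=(\rho_\lambda F(\lambda))_\lambda$ is an isomorphism onto $\ell^p(\Lambda)$, scaled so that $\|Fw\|_p\le\|\Phi F\|\le D\|Fw\|_p$. Put $\zeta_\lambda=(\lambda-b_j)/\delta$ and $r_\lambda=\kappa\rho_\lambda$, so that $\rho_\lambda F(\lambda)=r_\lambda UF(\zeta_\lambda)$. Taking $F=E1$ shows that $r_\lambda$ stays bounded as long as $\zeta_\lambda$ does. Let $c$ be supported on at most $n+1$ nodes with $\zeta_\lambda$ in a fixed disk. From $\|\Phi^*c\|\ge\|c\|_{\ell^{p'}}$ and \eqref{taylor} we obtain
\begin{equation}\label{indep}
\sup\Big\{\Big|\sum_\lambda c_\lambda r_\lambda P(\zeta_\lambda)\Big|:P\in\mc{P}_n,\ \|Pv\|_p\le1\Big\}\ge(1-o(1))\|c\|_{\ell^{p'}} .
\end{equation}
Since $\dim\mc{P}_n=n$, each fixed disk contains at most $n$ of the points $\zeta_\lambda$ once $j$ is large.

Order the nodes by $|\zeta_\lambda|$ and pass to a subsequence. For some $n'\le n$, the first $n'$ pairs $(\zeta_\lambda,r_\lambda)$ then converge, while all other nodes satisfy $|\zeta_\lambda|\ge R_j$ with $R_j\to\infty$. The limits define a family of weighted evaluations on $\mc{P}_n\subset L^p(v)$. It satisfies (iii) by \eqref{indep}, and (i) because $\|\Phi EP\|\le D\|(EP)w\|_p$.

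For (ii), let $P\in\mc{P}_{n-1}$. Then $|P(\zeta)|\le C_PR_j^{-1}|\zeta|^{n-1}$ when $|\zeta|\ge R_j$. So the other nodes contribute at most $C_PR_j^{-1}\|\Phi E(\zeta^{n-1})\|=o(1)$ to $\|\Phi EP\|$, and (ii) follows from $\|\Phi EP\|\ge\|(EP)w\|_p$. Proposition \ref{realize} gives $D\ge\Gamma/10$ for every $m$, which proves (a).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm2}(b) with $p=\infty$, $w=1$ and a probability measure $\mu$ whose support is $X$. Then use $f-S_\nu f=(I-S_\nu)(f-P)$ for $P\in\mc{P}_n$.
\end{proof}

\end{document}
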